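\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\sps}{\Sigma\Pi\Sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\head}[1]{\vspace{2mm}\noindent{\bf #1}}

\begin{document}

\title{An exponential depth hierarchy theorem for arithmetic circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that one more layer of gates can make an arithmetic circuit exponentially smaller. Over every field and for every constant $\Gamma$, we give an explicit polynomial that has a formula of depth $\Gamma+1$ and size $s$, but needs circuits of size $2^{s^{\Omega(1)}}$ at depth $\Gamma$. This improves the superpolynomial separation of Limaye, Srinivasan and Tavenas~\cite{LST21}.

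The same method shows that homogenization is exponentially expensive. In positive characteristic, the elementary symmetric polynomials need homogeneous formulas of exponential size at every constant depth, and of superpolynomial size up to depth $o(\log d)$, where $d$ is the degree. This settles, in positive characteristic, the constant depth case of a question of Nisan and Wigderson~\cite{NW96}. In characteristic zero, any homogenization of subexponential cost must double the product-depth.

Our complexity measure is a weighted dimension of multilinear shifts, which are related to the {\it bounded support} shifts of Kumar and Saraf~\cite{KS13}. It is accurate enough to tell how much a single layer of a circuit can do, and the answer depends on the characteristic.
\end{abstract}

\section{Introduction}

A depth hierarchy theorem says that circuits of depth $\Gamma+1$ can be much smaller than equivalent circuits of depth $\Gamma$. For Boolean circuits with AND, OR and NOT gates, H{\aa}stad~\cite{Has86} proved that the gap is exponential at every constant depth. For arithmetic circuits, an exponential hierarchy is known when the circuits are required to be multilinear~\cite{CELS18}. For unrestricted arithmetic circuits, whether the gap is exponential has remained open.

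Most lower bounds for bounded depth circuits descend from the partial derivative method of Nisan and Wigderson~\cite{NW96} and its shifted version~\cite{Kay12,GKKS14}. Kumar and Saraf~\cite{KS13} proposed to control the {\it support} of the shifting monomials, and combined this with random restrictions to handle homogeneous depth 4 circuits. Shifts by multilinear monomials then gave exponential bounds for that model~\cite{KLSS17,KS17}. Limaye, Srinivasan and Tavenas~\cite{LST21} proved superpolynomial lower bounds at every constant depth, and obtained the first depth hierarchy theorem for unrestricted circuits in characteristic zero. Their lower bounds were later sharpened~\cite{BDS22}, rederived by shifted partial derivatives~\cite{AGKST23}, and extended to all fields~\cite{For24}. These arguments work with polynomials of polylogarithmic degree, so the gaps they give are at most quasipolynomial. Recently, an exponential bound was proved for homogeneous circuits of depth 5 in characteristic zero~\cite{OAI26}.

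Better lower bounds do not by themselves give an exponential hierarchy. A superpolynomial gap between adjacent depths follows from a gap between two distant depths, because a simulation of polynomial cost could be applied repeatedly. This reasoning fails for exponential gaps, since the composition of two subexponential functions need not be subexponential. One needs upper and lower bounds that meet at a single layer.

A related question concerns homogeneity. Ben-Or observed that over large fields the elementary symmetric polynomials have depth 3 formulas of quadratic size. Nisan and Wigderson~\cite{NW96} showed that homogeneous depth 3 circuits for them must be exponentially large, and raised the question of whether homogeneous formulas of larger depth are also weak. Lower bounds are known for homogeneous multilinear formulas~\cite{HY11}, for depth 4 with bounded bottom fan-in~\cite{FLMS17}, and, for other polynomials, in a weighted model~\cite{FLST24}. As far as we know, no superpolynomial bound for homogeneous depth 4 circuits computing these polynomials was known over any algebraically closed field.

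\head{Our Results:} Our main theorem gives an exponential gap between adjacent depths, with no restriction on the circuits or on the field.

\begin{thm}[Exponential depth hierarchy]\label{thm:main}
For every field $\F$ there is a constant $C$, depending only on its characteristic, such that the following holds for all integers $\Gamma,N\ge2$. There is an explicit polynomial over $\F$ which has a formula of depth $\Gamma+1$ and size at most $N^{C^\Gamma}$, while every circuit of depth $\Gamma$ for it has size at least $2^N$.
\end{thm}

In terms of the size $s$ of the formula, the lower bound is $2^{s^{\eps}}$ with $\eps=C^{-\Gamma}$. The gap remains superpolynomial for $\Gamma$ up to a small constant times $\log\log s$.

On the way to Theorem~\ref{thm:main}, we determine the complexity measure of the elementary symmetric polynomial $E_d$ of degree $d$ up to polynomial factors. This already has the following consequence.

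\begin{thm}[Homogeneous formulas in positive characteristic]\label{thm:esym}
Let $\F$ have characteristic $p>0$, and let $n\ge d^2$. Every homogeneous formula of product-depth $\Delta\ge1$ for $E_d(x_1,\dots,x_n)$ has size at least
\[
\frac{1}{10d^2}\exp\Big(\frac{\Delta(d^{1/\Delta}-1)}{p}\Big).
\]
\end{thm}

Fix $p$ and take $n=d^2$. The bound is exponential for constant $\Delta$ and superpolynomial for all $\Delta=o(\log d)$. It is close to optimal, since divide and conquer gives size $n^{O(\Delta d^{1/\Delta})}$. So over infinite fields of positive characteristic, depth 3 formulas cannot be efficiently homogenized into any constant depth.

We do not settle the question of Nisan and Wigderson in characteristic zero. There we show that the doubling of product-depth in the known homogenization~\cite{SW01,LST21} cannot be avoided at subexponential cost.

\begin{thm}[Homogenization doubles the depth]\label{thm:double}
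There is a constant $C$ such that the following holds in characteristic zero, for all $\Delta\ge1$ and $N\ge2$. There is an explicit homogeneous polynomial which has a formula of product-depth $\Delta$ and size at most $N^{C^\Delta}$, while every homogeneous formula of product-depth $2\Delta-1$ for it has size at least $2^N$.
\end{thm}

\head{Organization of the paper:} Section~\ref{sec:overview} describes the ideas and their sources, and Section~\ref{sec:prelims} defines the measure. Section~\ref{sec:esym} proves Theorem~\ref{thm:esym}. Section~\ref{sec:formulas} bounds the measure of bounded depth formulas, and Section~\ref{sec:hard} constructs the hard polynomials. Section~\ref{sec:final} proves Theorems~\ref{thm:main} and~\ref{thm:double}. Section~\ref{sec:open} lists some open problems.

\section{Proof Overview}\label{sec:overview}

The proof in~\cite{KS13} rests on two observations. Shifts should be chosen according to their support, and a random restriction destroys monomials of large support. Our measure has a loose analogue of each. As in~\cite{KLSS17}, we shift by multilinear monomials and discard every term that is not multilinear. Instead of fixing the support size of the shifts, we weight them as if each variable entered the support independently at random. The measure $\nu(g)$ is the weighted dimension of the space of shifts of $g$.

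With uniform weights, multiplication by a new variable halves the measure, just as a random restriction halves the chance that a monomial survives. In characteristic $p$, multiplication by {\it any} nonconstant homogeneous polynomial loses a constant factor, because its $p$th power has no multilinear terms. The elementary symmetric polynomials have large measure, and Theorem~\ref{thm:esym} follows.

For the hierarchy we use two kinds of variables, one with a positive weight and one with a negative weight. A factor of total weight $\delta$ then costs $e^{-|\delta|/2}$. We choose the ratio of the two weights by its continued fraction, so that much better balanced monomials first become available at each of the degrees $D_2\ll D_3\ll\cdots$. We call the step from $D_k$ to $D_{k+1}$ a {\it level}.

The main work is to count the levels that one layer of product gates can climb. We factor a product as a part whose terms all have positive weight, times a part whose terms all have negative weight. In characteristic $p$ this can be done one input at a time, and a product gate climbs one level. In characteristic zero we factor twice, inside a logarithm and inside an exponential, and a product gate climbs two levels. Both counts are attained by explicit formulas, and this gives the hierarchy.

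Several ingredients come from earlier work. Unbalanced weights chosen by Diophantine approximation are due to~\cite{LST21}; see also~\cite{BDS22,AGKST23}. We take from~\cite{OAI26} the idea of letting the variables act as commuting operators, and of reordering a product so that it passes through a small space. Lemma~\ref{lem:basic}(2) is a weighted form of that idea. Passing from products to power sums goes back to~\cite{SW01}. Lemma~\ref{lem:twolevels} is a variant of Saxena's duality trick~\cite{Sax08}, as used in~\cite{GKKS16}.

\section{Preliminaries and Notations}\label{sec:prelims}

\noindent{\bf Arithmetic Circuits:} Leaves are labelled by variables or constants. Sum gates compute arbitrary linear combinations, and all gates have unbounded fan-in. The {\it size} is the number of edges. The {\it depth} is the largest number of gates on a path from the output to a leaf, and the {\it product-depth} counts only product gates. A {\it formula} is a circuit whose graph is a tree. It is {\it homogeneous} if every gate computes a homogeneous polynomial.

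A circuit of size $s$ and depth $\Gamma$ unfolds into a formula with at most $s^\Gamma$ leaves. Adjacent gates of the same type in a formula can be merged without changing its leaves.

\head{Weighted Shifts:} The variables are of two kinds. A monomial with degree $i$ in the first kind and degree $j$ in the second has {\it bidegree} $b=(i,j)$ and degree $|b|=i+j$. For real parameters $\alpha,\beta\ge0$, its {\it weight} is
\[
\delta(b)=i\alpha-j\beta.
\]
We write $g_b$ for the component of $g$ of bidegree $b$.

For a finite set $X$ of variables, let $R=\F[X]/(x^2:x\in X)$. The multilinear monomials form a basis of $R$. A subspace $V\subseteq R$ is {\it graded} if it is the direct sum of its components $V_b$, and then we put
\[
Z(V)=\sum_b e^{-\delta(b)}\dim V_b.
\]
After division by $Z(R)$, these masses describe a random monomial in which each variable of weight $\delta$ occurs independently with probability $1/(1+e^\delta)$.

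\begin{define}[Weighted dimension of shifts]
A \emph{shift space} is a nonzero graded ideal $M$ of $R$. For a bihomogeneous polynomial $g$ of weight $\delta$, let
\[
\nu_M(g)=e^{\delta/2}\,\frac{Z(gM)}{Z(M)}.
\]
\end{define}

We omit $M$ when it is clear. The measure is unchanged if we extend the field or multiply $g$ by a nonzero scalar. A single variable of weight $\delta$ has $\nu_R=1/(2\cosh(\delta/2))\ge e^{-|\delta|/2}/2$.

\begin{lem}\label{lem:basic}
Let $g,h$ be bihomogeneous.
\begin{enumerate}
\item If they have the same bidegree, then $\nu(g+h)\le\nu(g)+\nu(h)$.
\item If $h$ has weight $\delta$, then $\nu(gh)\le e^{-|\delta|/2}\nu(g)$. In particular, $\nu(h)\le e^{-|\delta|/2}$.
\item If $(g,M)$ and $(h,M')$ use disjoint sets of variables, then $\nu_{M\otimes M'}(gh)=\nu_M(g)\,\nu_{M'}(h)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first item follows from $(g+h)M\subseteq gM+hM$. For the second, let $V=gM$. Since $V$ is an ideal, $hV\subseteq V$, and so $Z(hV)\le Z(V)$. Also, each component of $hV$ is the image of a component of $V$ whose weight is smaller by $\delta$, and so $Z(hV)\le e^{-\delta}Z(V)$. Together these give $e^{\delta/2}Z(hV)\le e^{-|\delta|/2}Z(V)$. The third item holds because $Z$ is multiplicative under tensor products.
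\end{proof}

\head{Inclusion Matrices:} Let $W_{h,k}$ be the $0/1$ matrix which records inclusions between the $h$-subsets and the $k$-subsets of an $r$-element set.

\begin{thm}[Wilson~\cite{Wil90}]\label{thm:wilson}
If $0\le h\le k\le r-h$, then invertible integer row and column operations bring $W_{h,k}$ to a diagonal form with entries $\binom{k-i}{h-i}$ of multiplicity $\binom ri-\binom r{i-1}$, for $0\le i\le h$.
\end{thm}

\begin{cor}\label{cor:inclusion}
For $0\le h\le k\le r$, the rank of $W_{h,k}$ over any field is at least $\frac1{r+1}\min\{\binom rh,\binom rk\}$.
\end{cor}

\begin{proof}
If $h+k\le r$, the entries with $i=h$ equal $1$, and there are $\binom rh\frac{r-2h+1}{r-h+1}\ge\binom rh/(r+1)$ of them. Otherwise, take complements of all sets and transpose.
\end{proof}

\head{Binomial Estimates:} We use the standard bound $1/\sqrt{r\vartheta(1-\vartheta)}$ on every point probability of the binomial distribution $\mathrm{Bin}(r,\vartheta)$. For $\vartheta=1/2$ we use the sharper bound $\sqrt{2/(\pi r)}<0.8/\sqrt r$.

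\section{Lower bounds for the elementary symmetric polynomials}\label{sec:esym}

We prove Theorem~\ref{thm:esym} by comparing the measure of a homogeneous formula with that of $E_d$. The estimates for $E_d$ allow general weights, since we will need them again in Section~\ref{sec:hard}.

\subsection{Complexity of homogeneous formulas}

In this subsection $\F$ has characteristic $p>0$, all variables are of the first kind, $\alpha=0$ and $M=R$. Thus $\nu(g)=\dim(gR)/\dim R$.

\begin{lem}\label{lem:nilpotent}
If $g,h$ are homogeneous and $h$ is nonconstant, then $\nu(gh)\le e^{-1/p}\nu(g)$.
\end{lem}

\begin{proof}
The $p$th power is additive and sends every nonconstant monomial to zero in $R$. Hence $h^p=0$ in $R$. So multiplication by $h$ on $gR$ has nilpotent Jordan blocks of size at most $p$. Its rank is therefore at most $(1-1/p)\dim(gR)$.
\end{proof}

\begin{cor}\label{cor:homformula}
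Let $g$ have degree $d\ge1$ and a homogeneous formula with $S$ leaves and product-depth at most $\Delta\ge1$. Then $\nu(g)\le S\exp(-\Delta(d^{1/\Delta}-1)/p)$.
\end{cor}

\begin{proof}
We induct on the formula. The claim is clear for $d=1$. At a sum gate, apply subadditivity to the inputs of degree $d$; any other inputs cancel. At a product gate with $m$ nonconstant inputs, let $g'$ be an input of the largest degree $d'\ge d/m$. Lemma~\ref{lem:nilpotent} gives $\nu(g)\le e^{-(m-1)/p}\nu(g')$. If $\Delta=1$, then $m=d$ and we are done. Otherwise, apply the induction hypothesis to $g'$ with $\Delta-1$. The inequality of arithmetic and geometric means gives
\[
m+(\Delta-1)(d')^{1/(\Delta-1)}\ge\Delta(md')^{1/\Delta}\ge\Delta d^{1/\Delta},
\]
which completes the induction.
\end{proof}

\subsection{Lower bound on the complexity of $E_a$}

The next two lemmas hold over every field.

\begin{lem}\label{lem:cube}
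Let $y_1,\dots,y_r$ be variables that all have the same real weight $\delta$. Let $P$ be the distribution $\mathrm{Bin}(r,1/(1+e^\delta))$, and let $P^*=\max_hP(h)$. For $a\ge1$,
\[
\nu_R\big(E_a(y_1,\dots,y_r)\big)\ge e^{-a|\delta|/2}\,\frac{1-aP^*}{r+1}.
\]
\end{lem}

\begin{proof}
Multiplication by $E_a$ from degree $h$ to degree $h+a$ has the matrix $W_{h,h+a}$. The monomials of degree $h$ carry a fraction $P(h)$ of $Z(R)$. By Corollary~\ref{cor:inclusion},
\[
\nu_R(E_a)\ge\frac{e^{a\delta/2}}{r+1}\sum_h\min\{e^{-a\delta}P(h),P(h+a)\}
\ge\frac{e^{-a|\delta|/2}}{r+1}\sum_h\min\{P(h),P(h+a)\}.
\]
Since $P$ is unimodal, $\sum_h\max\{0,P(h)-P(h+1)\}=P^*$. Using this $a$ times shows that the last sum is at least $1-aP^*$.
\end{proof}

We can replace the variables by copies of any square-zero element whose measure is not too small.

\begin{lem}\label{lem:amplify}
Let $M$ be a shift space. Let $w$ be bihomogeneous of weight $\delta$, with $|\delta|\le1$ and $w^2=0$ in $R$. Let $w_1,\dots,w_K$ be copies of $w$ on disjoint sets of variables. If $a\ge1$ and $K\nu_M(w)\ge100a^2$, then
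\[
\nu_{M^{\otimes K}}\big(E_a(w_1,\dots,w_K)\big)\ge\frac{e^{-a|\delta|/2}}{8K}.
\]
\end{lem}

\begin{proof}
Choose a bihomogeneous basis of $wM$, choose bihomogeneous preimages of its elements, and extend the basis of $wM$ to a bihomogeneous basis of the kernel of $w$ on $M$. This splits $M$ into {\it pairs}, spanned by $v$ and $wv$, and {\it singletons}, which $w$ sends to zero. The pairs carry the following fraction of $Z(M)$:
\[
\rho=(1+e^\delta)\frac{Z(wM)}{Z(M)}=2\cosh(\delta/2)\,\nu_M(w)\ge\nu_M(w).
\]

Choosing one block in each tensor factor gives a subspace invariant under $w_1,\dots,w_K$, and $M^{\otimes K}$ is the direct sum of these subspaces. Suppose that $r$ of the chosen blocks are pairs. Up to a shift of bidegrees, the subspace is then the algebra of Lemma~\ref{lem:cube}. The corresponding $r$ elements $w_j$ act as its variables, and the others act as zero. So the measure we want is an average of the measures in that lemma, with $r$ distributed as $\mathrm{Bin}(K,\rho)$.

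The mean of $r$ is at least $100a^2$. By Chebyshev's inequality, $r\ge50a^2$ with probability at least $1/2$. Since $|\delta|\le1$, we have $P^*\le3/\sqrt r$, and so $aP^*\le1/2$ for these $r$. Finally, $r+1\le2K$.
\end{proof}

\subsection{Size lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:esym}]
Set all but $d^2$ variables to zero. Lemma~\ref{lem:cube}, with $\delta=0$, $a=d$ and $r=d^2$, gives $\nu(E_d)\ge0.2/(d^2+1)\ge1/(10d^2)$. The theorem now follows from Corollary~\ref{cor:homformula}.
\end{proof}

\section{Complexity of bounded depth formulas}\label{sec:formulas}

From now on we fix integers $L\ge3$ and $t\ge C_0^L$, where $C_0$ is a sufficiently large constant. All constants may depend on the characteristic. Those hidden in $O(\cdot)$ do not depend on $C_0$.

\subsection{Choice of the weights}

In characteristic $p$, put $q=p$ and $a_1=8p$. In characteristic zero, put $q=2$ and $a_1=1$. Define bidegrees $b_k$ and their degrees $D_k=|b_k|$ by
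\[
b_0=(1,0),\qquad b_1=(0,1),\qquad b_{k+1}=b_{k-1}+a_kb_k\quad(1\le k<L).
\]
Here we set $T_2=2$, and for $2\le k<L$ we set
\[
T_{k+1}=tD_k^2,\qquad a_k=\text{the least power of $q$ that is at least }qT_{k+1}^3.
\]
For $2\le k\le L$ we then have
\begin{equation}\label{eq:thresholds}
T_k\le D_k,\qquad\text{and}\qquad pT_k^3\le D_k\ \text{ in characteristic }p.
\end{equation}
Since $D_{k+1}\le2q^2t^3D_k^7$ for $k\ge2$, the final degree $d=D_L$ is at most $t^{2^{O(L)}}$.

Let $\sigma=16\ln d$. Choose $\alpha,\beta>0$ such that $\alpha+\beta=\sigma$ and $\delta(b_L)=0$, and write $\delta_k=\delta(b_k)$.

\begin{lem}\label{lem:weights}
\begin{enumerate}
\item For $2\le k<L$, we have $a_k|\delta_k|\le\sigma$ and $|\delta_k|\le1$.
\item For $2\le k\le L$, every bidegree $b$ with $0<|b|<D_k$ has $|\delta(b)|\ge\sigma/(2D_k)$.
\end{enumerate}
\end{lem}

\begin{proof}
By induction, $b_{k-1}$ and $b_k$ form a basis of $\mathbb Z^2$. As $\delta_L=0$, this forces $\delta_{L-1}\ne0$. Running the recurrence $\delta_{k-1}=\delta_{k+1}-a_k\delta_k$ backwards shows that the signs alternate and that
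\[
|\delta_{k-1}|=a_k|\delta_k|+|\delta_{k+1}|.
\]
In particular, $|\delta_k|$ is nonincreasing and $a_k|\delta_k|\le|\delta_0|\le\sigma$. The two recurrences also show that $D_k|\delta_{k-1}|+D_{k-1}|\delta_k|$ does not depend on $k$. At $k=1$ it equals $\sigma$, and its first term is the larger one. Hence
\[
\frac{\sigma}{2D_k}\le|\delta_{k-1}|\le\frac{\sigma}{D_k}.
\]
For $k\ge2$, this gives $|\delta_k|\le\sigma/D_3\le2^{O(L)}\ln t/t\le1$.

For the second item, write $b=mb_{k-1}+m'b_k$ with integers $m,m'$. The condition $0<mD_{k-1}+m'D_k<D_k$ forces $m\ne0$ and $mm'\le0$. Since $\delta_{k-1}\delta_k\le0$, we get $|\delta(b)|=|m||\delta_{k-1}|+|m'||\delta_k|\ge|\delta_{k-1}|$.
\end{proof}

\subsection{Effect of a product gate}

Fix any shift space $M$. We may extend the field, so we assume in this section that it is infinite. All computations take place in $R$. For an arbitrary polynomial $g$ and $2\le k\le L$, define
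\[
\nu^{(k)}(g)=\max\{\nu_M(g_b):T_k\le|b|\le d\}.
\]
This quantity is subadditive in $g$ and nonincreasing in $k$. It vanishes on variables and constants. Let $B=(d+1)^2$, which bounds the number of bidegrees of degree at most $d$.

We also define two subalgebras of $R$. The algebra $A_k^+$ is spanned by the monomials whose bidegree satisfies $\delta(b)\ge2|b|/D_k^2$, and $A_k^-$ by those with $\delta(b)\le-2|b|/D_k^2$. Since $\sigma\ge4$, Lemma~\ref{lem:weights}(2) shows that
\begin{equation}\label{eq:split}
\text{every monomial of degree less than $D_k$ lies in $A_k^+$ or in $A_k^-$.}
\end{equation}

\begin{lem}\label{lem:two}
Let $2\le k<L$.
\begin{enumerate}
\item If $g$ has no terms of degree less than $T_k$, then $\nu^{(k)}(gh)\le B\nu^{(k)}(g)$ for every $h$.
\item If $P^+\in A_k^+$ and $P^-\in A_k^-$, then $\nu^{(k+1)}(P^+P^-)\le Be^{-t}$.
\end{enumerate}
\end{lem}

\begin{proof}
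A component of a product, in a bidegree $b$ with $|b|\le d$, is a sum of at most $B$ products of components. Apply Lemma~\ref{lem:basic}(2) to each of them. In the first case, $\nu(g_{b'}h_{b''})\le\nu(g_{b'})\le\nu^{(k)}(g)$. In the second case, if $|b|\ge T_{k+1}=tD_k^2$, then
\[
\nu(P^+_{b'}P^-_{b''})\le e^{-(|\delta(b')|+|\delta(b'')|)/2}\le e^{-|b|/D_k^2}\le e^{-t}.\qedhere
\]
\end{proof}

The following lemma counts the levels climbed by a product gate.

\begin{lem}\label{lem:product}
Let $h=h_1\cdots h_m$, let $k\ge2$, and put $\eta=\sum_j(\nu^{(k)}(h_j)+e^{-t})$. Then $\nu^{(k')}(h)\le2B^4\eta$ in each of the following cases, provided that $k'\le L$.
\begin{enumerate}
\item[(a)] The characteristic is $p>0$, and $k'=k+1$.
\item[(b)] The characteristic is zero, and $k'=k+2$.
\item[(c)] All the $h_j$ are homogeneous, and $k'=k+1$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a) and (b), we first normalize the constant terms. If more than $d$ factors have constant term zero, then $h$ has no terms of degree at most $d$ and we are done. Otherwise, add a parameter $z$ to each such factor, and interpolate the value at $z=0$ from $d+1$ nonzero values of $z$. This writes $h$ as a linear combination of $d+1\le B$ products
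\[
H=\prod_{j=1}^m(1+Q_j),
\]
where $Q_j$ is a scalar multiple of the nonconstant part of $h_j$. So it suffices to show that $\nu^{(k')}(H)\le2B^3\eta$. Write $Q_j=Q_j'+Q_j''$, where $Q_j'$ collects the terms of degree less than $T_k$.

\head{Case (a):} The difference $H-\prod_j(1+Q_j')$ is a sum over $j$ of a multiple of $Q_j''$. By Lemma~\ref{lem:two}(1), it contributes at most $B\eta$.

Fix $j$, and let $G$ be the graded subalgebra of $R$ generated by the components of $Q_j'$. There are at most $T_k^2$ such components. Each has degree less than $T_k$, and each has $p$th power zero. So all elements of $G$ have degree less than $pT_k^3\le D_k$. By~\eqref{eq:split}, every bihomogeneous element of $G$ lies in $A_k^+$ or in $A_k^-$.

We claim that $1+Q_j'=P_j^+P_j^-$ with $P_j^\pm\in G\cap A_k^\pm$. Start with $P_j^+=P_j^-=1$. Suppose that the equation holds in all degrees less than $i$, where $i\ge1$. The error in degree $i$ lies in $G$. Add its components of positive weight to $P_j^+$, and those of negative weight to $P_j^-$. The equation now holds in degree $i$ as well. This proves the claim by induction on $i$.

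Hence $\prod_j(1+Q_j')=(\prod_jP_j^+)(\prod_jP_j^-)$. By Lemma~\ref{lem:two}(2), it contributes at most $Be^{-t}\le B\eta$.

\head{Case (b):} Elements of $R$ without a constant term are nilpotent, so we may use the power series $\log$ and $\exp$. The difference $\log(1+Q_j)-\log(1+Q_j')$ is a multiple of $Q_j''$. By~\eqref{eq:thresholds} and~\eqref{eq:split}, we have $Q_j'=Q_j^++Q_j^-$, where $Q_j^\pm\in A_k^\pm$ have no constant terms. Therefore
\[
\log(1+Q_j')=\sum_{i\ge0}(Q_j^+)^iH_{j,i},
\]
where each $H_{j,i}$ is a polynomial in $Q_j^-$ and so lies in $A_k^-$. Only the terms with $i\le d$ contribute to degrees at most $d$. Both parts of Lemma~\ref{lem:two} now give
\[
\nu^{(k+1)}(\log(1+Q_j))\le B\nu^{(k)}(h_j)+(d+1)Be^{-t}.
\]
So $\Lambda=\sum_j\log(1+Q_j)$ satisfies $\nu^{(k+1)}(\Lambda)\le B^2\eta$.

We repeat the argument one level higher, for $H=\exp\Lambda$. Write $\Lambda=\Lambda^++\Lambda^-+\Lambda''$. Here $\Lambda''$ collects the terms of degree at least $T_{k+1}$, and $\Lambda^\pm\in A_{k+1}^\pm$ have no constant terms. Then $H-\exp(\Lambda^+)\exp(\Lambda^-)$ is a multiple of $\Lambda''$. Lemma~\ref{lem:two}, with $k+1$ in place of $k$, gives
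\[
\nu^{(k+2)}(H)\le B^3\eta+Be^{-t}\le2B^3\eta.
\]

\head{Case (c):} We may assume that the factors are nonconstant and that $T_{k+1}\le\deg h\le d$. If some factor has degree at least $T_k$, use Lemma~\ref{lem:two}(1). Otherwise, $m\ge T_{k+1}/T_k\ge tD_k$. Expanding each factor into its components, we get
\[
\nu^{(k+1)}(h)\le\prod_{j=1}^m\ \sum_{|b|=\deg h_j}e^{-|\delta(b)|/2}.
\]
Each inner sum has at most $d$ terms, and their weights form an arithmetic progression with difference $\sigma$. At most one of these weights is smaller than $\sigma/2$ in absolute value, and Lemma~\ref{lem:weights}(2) applies to it. Since $\sigma=16\ln d\ge8$ and $2\le D_k\le d$, the inner sum is at most
\[
e^{-\sigma/(4D_k)}+de^{-\sigma/4}\le e^{-2/D_k}+d^{-3}\le e^{-1/D_k}.
\]
The product is therefore at most $e^{-m/D_k}\le e^{-t}$.
\end{proof}

\begin{cor}[Upper bound on formula complexity]\label{cor:formula}
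Let $g$ have a formula with $S$ leaves and product-depth at most $\Delta$. Assume one of the following.
\begin{enumerate}
\item[(a)] The characteristic is positive, and $L=\Delta+2$.
\item[(b)] The characteristic is zero, and $L=2\Delta+2$.
\item[(c)] The formula is homogeneous, and $L=\Delta+2$.
\end{enumerate}
Then $\nu^{(L)}(g)\le(4B^4)^\Delta Se^{-t}$ for every shift space.
\end{cor}

\begin{proof}
Let $k_i=2i+2$ in case (b), and $k_i=i+2$ otherwise. We show by induction that a subformula with $S'$ leaves and product-depth at most $i$ satisfies $\nu^{(k_i)}\le(4B^4)^iS'e^{-t}$. Leaves contribute zero, and sum gates are handled by subadditivity. At a product gate, the induction hypothesis gives $\eta\le2(4B^4)^{i-1}S'e^{-t}$, and we apply Lemma~\ref{lem:product}.
\end{proof}

\section{The hard polynomials}\label{sec:hard}

We now construct polynomials that climb levels as quickly as Lemma~\ref{lem:product} allows. Define integers
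\[
U_1=U_2=2^{D_2}d^{16},\qquad K_k=400d^2U_k,\qquad U_{k+1}=8d^{16}K_kU_{k-1}\quad(2\le k<L).
\]
All of them are at most $t^{2^{O(L)}}$.

Let $g_1=y$ and $g_2=x\,y_1\cdots y_{a_1}$, where $x$ is of the first kind and the $y$ variables are of the second kind. For $2\le k<L$, take one copy of $g_{k-1}$ and $K_k$ copies $g_{k,1},\dots,g_{k,K_k}$ of $g_k$, all on disjoint sets of variables. Put
\[
g_{k+1}=
\begin{cases}
g_{k-1}\cdot\big(\sum_jg_{k,j}\big)^{a_k}&\text{in characteristic zero},\\[1mm]
g_{k-1}\cdot\big(\prod_j(1+g_{k,j})-1\big)&\text{in characteristic }p.
\end{cases}
\]
For the analysis, we define polynomials on the same variables by $\hat g_1=g_1$, $\hat g_2=g_2$ and
\[
\hat g_{k+1}=\hat g_{k-1}\cdot E_{a_k}(\hat g_{k,1},\dots,\hat g_{k,K_k}).
\]
The polynomial $\hat g_k$ has bidegree $b_k$. Each of $g_k$ and $\hat g_k$ is a single variable times a polynomial in the other variables. So both have square zero in $R$, and we can multiply $g_k$ by any scalar by rescaling that variable.

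\subsection{Small formulas for $g_k$}

In characteristic zero, we have to fit two steps of the recursion into one layer of product gates.

\begin{lem}\label{lem:twolevels}
In characteristic zero, $\big(\sum_{j=1}^Ku_jv_j^c\big)^a$ has a $\sps$ formula of size $\mathrm{poly}(K,c,a)$ in the variables $u_j,v_j$.
\end{lem}

\begin{proof}
Let $\varphi(z)=\prod_{r=1}^{c+1}(1+rz)$. By partial fractions, there are rationals $\gamma_r$ with
\[
\sum_{r=1}^{c+1}\frac{\gamma_r}{1+rz}=\frac{z^c}{\varphi(z)}.
\]
With new parameters $\tau$ and $\xi$, put
\[
\Phi=\prod_{j=1}^K\prod_{r=1}^{c+1}(1+r\tau v_j+\xi\gamma_ru_j),\qquad\Phi_0=\Phi|_{\xi=0}.
\]
The coefficient of $\xi$ in $\Phi$ is
\[
\Phi_0\sum_j\frac{u_j\tau^cv_j^c}{\varphi(\tau v_j)}=\tau^c\sum_ju_jv_j^c+O(\tau^{c+1}).
\]
So the required polynomial is the coefficient of $\xi^a\tau^{ac}$ in $(\Phi-\Phi_0)^a$. For fixed $\tau$ and $\xi$, the binomial theorem writes $(\Phi-\Phi_0)^a$ as a linear combination of $a+1$ products, each of $aK(c+1)$ affine forms. Interpolation in $\tau$ and $\xi$ extracts the coefficient.
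\end{proof}

\begin{lem}\label{lem:upper}
For $2\le k\le L$, the polynomial $g_k$ has a formula of size $t^{2^{O(L)}}$ whose output is a sum gate. Its depth is at most $k$ in characteristic zero, and at most $2k-2$ in characteristic $p$.
\end{lem}

\begin{proof}
With a sum gate at the output, $g_1$ has depth 1 and $g_2$ has depth 2. In characteristic $p$, use
\[
g_{k+1}=g_{k-1}\prod_j(1+g_{k,j})-g_{k-1}.
\]
Merging adjacent sum gates, we see that each step adds two to the depth.

In characteristic zero, $g_3=y\,(\sum_jx_jy_j)^{a_2}$ has depth 3 by Lemma~\ref{lem:twolevels}. For $k\ge2$, two steps of the recursion give
\[
g_{k+2}=g_k\cdot\Big(\sum_ju_jv_j^{a_k}\Big)^{a_{k+1}},
\]
where $u_j$ is a copy of $g_{k-1}$ and $v_j$ is a sum of copies of $g_k$. Apply Lemma~\ref{lem:twolevels}, and feed the outer factor $g_k$ into every product gate. The bottom sum gates merge with the output gates of the copies. So the depth of $g_{k+2}$ exceeds the bound for $g_k$ by at most two.

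In both cases there are at most $L$ steps, and each multiplies the size by $t^{2^{O(L)}}$.
\end{proof}

\subsection{Lower bound on the complexity of $g_k$}

In characteristic $p$, the polynomial $g_k$ is not homogeneous. Over a small field we cannot extract $\hat g_k$ from it by interpolation. Instead, we remove the terms of too low a degree by our choice of shift space, and those of too high a degree by rescaling.

Let $\eps$ be an indeterminate. We write $O(\eps^i)$ for an operator on a shift space whose matrix, in a basis defined over $\F$, has entries in $\eps^i\F[\eps]$.

\begin{lem}\label{lem:hard}
For $1\le k\le L$, there is a shift space $M_k$ in the variables of $g_k$ with the following properties.
\begin{enumerate}
\item $\nu_{M_k}(\hat g_k)\ge1/U_k$.
\item The variables can be multiplied by nonzero elements of $\F(\eps)$ so that $g_k$ then acts on $M_k$ as $\hat g_k+O(\eps)$.
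\end{enumerate}
\end{lem}

\begin{proof}
For $k=1,2$, take $M_k=R$. The second item is trivial. The first follows from the value of $\nu$ on a variable, since $\alpha+a_1\beta\le2\sigma$ and $e^\sigma=d^{16}$.

For the induction step, let $k\ge2$. Write $a=a_k$ and $K=K_k$, and abbreviate $E_m(\hat g_{k,1},\dots,\hat g_{k,K})$ to $E_m$. Since the $\hat g_{k,j}$ have square zero, we have in $R$
\begin{equation}\label{eq:divided}
E_mE_{m'}=\binom{m+m'}{m}E_{m+m'}.
\end{equation}
For $1\le m\le2a$ we have $K/U_k=400d^2\ge100m^2$. So Lemmas~\ref{lem:amplify} and~\ref{lem:weights}(1) give
\begin{equation}\label{eq:Em}
\nu_{M_k^{\otimes K}}(E_m)\ge\frac{e^{-\sigma}}{8K}=\frac1{8d^{16}K}\qquad(1\le m\le2a).
\end{equation}

\head{Characteristic zero:} Take $M_{k+1}=M_{k-1}\otimes M_k^{\otimes K}$. The first item follows from~\eqref{eq:Em} and Lemma~\ref{lem:basic}(3). By~\eqref{eq:divided}, $E_1^a=a!\,E_a$. So, by induction, $g_{k+1}$ is a nonzero scalar multiple of $\hat g_{k+1}$ in $R$. Rescaling one variable gives the second item.

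\head{Characteristic $p$:} Put
\[
M'=E_{a-1}M_k^{\otimes K},\qquad M_{k+1}=M_{k-1}\otimes M'.
\]
The ideal $M'$ is nonzero by~\eqref{eq:Em}. Recall that $a$ is a power of $p$. By Lucas' theorem, $\binom{m+a-1}{m}$ vanishes modulo $p$ for $0<m<a$, and is nonzero for $m=a$. By~\eqref{eq:divided}, the elements $E_1,\dots,E_{a-1}$ therefore annihilate $M'$, while $E_aM'=E_{2a-1}M_k^{\otimes K}$. Hence
\[
\nu_{M'}(E_a)=\frac{\nu_{M_k^{\otimes K}}(E_{2a-1})}{\nu_{M_k^{\otimes K}}(E_{a-1})}\ge\frac1{8d^{16}K},
\]
because the denominator is at most $1$. The first item follows from Lemma~\ref{lem:basic}(3).

For the second item, rescale each $g_{k,j}$ as in the induction hypothesis, but with $\eps^{a+1}$ in place of $\eps$. Then multiply it by $\eps$ by rescaling one variable. It now acts as $\eps\hat g_{k,j}+O(\eps^{a+2})$. So $\prod_j(1+g_{k,j})-1$ acts on $M_k^{\otimes K}$ as
\[
\sum_{m\ge1}\eps^mE_m+O(\eps^{a+2}).
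\]
On the invariant subspace $M'$, this is $\eps^aE_a+O(\eps^{a+1})$. Finally, rescale $g_{k-1}$ as in the induction hypothesis, and multiply it by $\eps^{-a}$.
\end{proof}

\section{Lower bounds for $g_L$}\label{sec:final}

We now compare the two bounds on the measure.

\begin{prop}\label{prop:leaves}
In each of the three cases of Corollary~\ref{cor:formula}, a formula of product-depth at most $\Delta$ for $g_L$ has at least $2^t$ leaves.
\end{prop}

\begin{proof}
Suppose that the formula has $S$ leaves. Work over $\F(\eps)$ with the shift space $M_L$, and rescale the variables as in Lemma~\ref{lem:hard}. This preserves the number of leaves, the product-depth and homogeneity.

The component of bidegree $b_L$ of the rescaled polynomial acts as $\hat g_L+O(\eps)$. A minor that is nonzero at $\eps=0$ is nonzero over $\F(\eps)$. So in each bidegree, the rank of this component is at least that of $\hat g_L$. Since $T_L\le|b_L|=d$, Corollary~\ref{cor:formula} gives
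\[
\frac1{U_L}\le(4B^4)^\Delta Se^{-t}.
\]
Thus $S\ge e^t/t^{2^{O(L)}}$. This is at least $2^t$, since $t\ge C_0^L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Delta=\lfloor\Gamma/2\rfloor$. Take $L=2\Delta+2$ in characteristic zero, and $L=\Delta+2$ otherwise. Take $t=NC_1^L$ for a sufficiently large integer constant $C_1\ge C_0$. Let $F=g_L+z$, where $z$ is a new variable. By Lemma~\ref{lem:upper}, $F$ has a formula of depth at most $2\Delta+2$ and size
\[
s_0\le t^{2^{O(L)}}\le N^{C^\Gamma}.
\]

Suppose that $F$ has a circuit of depth at most $2\Delta+1$ and size $s$. The polynomial $F$ is irreducible, since it is monic and linear in $z$. If the output is a product gate, one of its inputs therefore computes a nonzero scalar multiple of $F$, and we pass to that input. So we may assume that the output is a sum gate.

Unfold the circuit and merge adjacent gates of the same type. Along each path the gates now alternate, beginning with a sum gate. We obtain a formula of product-depth at most $\Delta$ with at most $s^{2\Delta+1}$ leaves. Setting $z=0$ and applying Proposition~\ref{prop:leaves}, we get
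\begin{equation}\label{eq:final}
s\ge2^{t/(2\Delta+1)}\ge2^N+s_0,
\end{equation}
where the last step uses the choice of $C_1$. This proves the theorem when $\Gamma=2\Delta+1$.

Now let $\Gamma=2\Delta$. In the formula for $F$, consider the gates at distance $2\Delta+1$ from the output. All their inputs are leaves. Replace each of these gates by a new variable, and let $F'$ be the resulting polynomial. It has a formula of depth at most $\Gamma+1$ and size at most $s_0$. Given a circuit of depth $\Gamma$ and size $s'$ for $F'$, we can restore the removed gates. This gives a circuit for $F$ of depth at most $2\Delta+1$ and size at most $s'+s_0$. By~\eqref{eq:final}, $s'\ge2^N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:double}]
Take $L=2\Delta+1$ and $t=NC_1^L$. In characteristic zero, $g_L$ is homogeneous. By Lemma~\ref{lem:upper}, it has a formula of size at most $N^{C^\Delta}$ and depth at most $2\Delta+1$ whose output is a sum gate. After merging gates, this formula has product-depth at most $\Delta$. On the other hand, $L=(2\Delta-1)+2$. So case (c) of Proposition~\ref{prop:leaves} shows that a homogeneous formula of product-depth $2\Delta-1$ for $g_L$ has at least $2^t\ge2^N$ leaves.
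\end{proof}

The recursion that defines $g_{2\Delta+1}$ is itself a homogeneous formula of product-depth $2\Delta$ and size $N^{2^{O(\Delta)}}$. So for this polynomial, product-depth $2\Delta$ is exactly where small homogeneous formulas begin to exist.

\section{Open Problems}\label{sec:open}

The exponent in Theorem~\ref{thm:main} decays exponentially with the depth. Can the gap be raised to $2^{s^{\Omega(1/\Gamma)}}$, as in the Boolean and multilinear hierarchies?

The question of Nisan and Wigderson remains open in characteristic zero, even at depth 4. Our measure cannot answer it, because $E_d$ equals $(x_1+\dots+x_n)^d/d!$ in $R$. In positive characteristic, it would be interesting to extend Theorem~\ref{thm:esym} to $n=O(d)$, and to formulas of product-depth $\Theta(\log d)$ and beyond.

\end{document}
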